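# Local consistency and $p$-groups solve every tractable CSP

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give one algorithm that decides every constraint satisfaction instance with a Taylor polymorphism in time $d^{O(d)}N^{O(1)}$, where $d$ is the domain size and $N$ is the input size. Thus all tractable finite-domain CSPs are solvable in polynomial time with a common exponent. The algorithm is a local consistency procedure whose test intersects cosets in finite $p$-groups. It never consults a polymorphism, and its analysis is a short new proof of the Bulatov–Zhuk dichotomy theorem. We deduce that a constant level of cohomological $k$-consistency solves each tractable CSP, which answers a question of Lichter and Pago, and that every tractable CSP is definable in fixed-point logic with rank.

## 1. Introduction

An *instance* $I$ consists of a finite nonempty set $V$ of variables, finite nonempty domains $A_x$ $(x\in V)$, and constraints $(C,R)$. Here $\emptyset\ne C\subseteq V$, and $R\subseteq\prod_{x\in C}A_x$ is listed tuple by tuple. We always include the *domain constraints* $(\{x\},A_x)$. Throughout, $N$ is the size of $I$, the number $d\ge2$ bounds all $|A_x|$, and $r$ bounds all $|C|$.

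A *polymorphism* is a family of operations $f_x:A_x^m\to A_x$ that preserves every $R$ coordinatewise. The instance is *Taylor* if it has a polymorphism of some arity $m\geq 3$ satisfying the weak near-unanimity (WNU) identities
$$f_x(v,u,\dots,u)=f_x(u,v,u,\dots,u)=\dots=f_x(u,\dots,u,v).$$
Idempotence is not required. If a finite relational structure $\mathbb B$ has no WNU polymorphism, then $\mathrm{CSP}(\mathbb B)$ is NP-complete [9, 17]. Otherwise all its instances are Taylor, and we call $\mathbb B$ *tractable*.

### Previous results

Bergman and DeMeo [5], among others, sought to solve Taylor instances by combining the two classical methods, local consistency and generalized Gaussian elimination. They treated commutative idempotent binars with at most four elements.

Bulatov [7] and Zhuk [20] proved that $\mathrm{CSP}(\mathbb B)$ is in P for every tractable $\mathbb B$, settling the Feder–Vardi conjecture [11]. Zhuk later simplified his proof [21]. Both algorithms use the algebraic structure of the template and recurse on the domain size, and the exponents in their time bounds grow with $d$. Exponents independent of $d$ were known for special classes, such as bounded width [1] and Mal'tsev templates [8].

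Much recent work looks for a simple algorithm that does not use polymorphisms.

* Lichter and Pago [15] showed that $\mathbb Z$-affine $k$-consistency, BLP+AIP and its hierarchy, and CLAP all fail on a tractable template. They asked whether some tractable template also defeats Ó Conghaile's cohomological $k$-consistency algorithm [18] for every constant $k$.
* Zhuk [22] proved that singleton BLP+AIP solves all tractable templates with $d\le7$, but fails on the dihedral group of order 8.
* Barto, Hadek and Zhuk [3] solved that example by the second level of an affine hierarchy.

### New results

**Theorem A.** *There is a deterministic algorithm, running in time $d^{O(d)}N^{O(1)}$ on all instances, that accepts every satisfiable instance and rejects every unsatisfiable Taylor instance. The implied constants are absolute, arities are unrestricted, and no polymorphism is supplied.*

**Theorem B.** *For $k\ge d^2+2r+2$, cohomological $k$-consistency decides every Taylor instance. This remains true if its linear systems are solved only modulo the primes $p\le d$.*

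**Corollary C.** *For every tractable finite structure $\mathbb B$ of finite signature, $\mathrm{CSP}(\mathbb B)$ is definable in fixed-point logic with rank* [10].

**Corollary D.** *Whether a given structure of size $N$ with $d$ elements is tractable can be decided in time $d^{O(d)}N^{O(1)}$.*

The algorithm of Theorem A is a combination of the kind sought in [5]: a consistency loop around a solver for coset constraints. We do not obtain a running time polynomial in $d$. That problem remains open.

### Tools and credit

Theorems A and B use two results on finite idempotent algebras with a Taylor term, such as a WNU or cyclic term. Neither depends on the dichotomy theorem.

* **(E1)** (Barto–Kozik [4].) Such an algebra $A$ has, for every prime $\ell>|A|$, a *cyclic* term: $c(x_1,\dots,x_\ell)=c(x_2,\dots,x_\ell,x_1)$.
* **(E2)** ([2, Corollary 4.5], refining the Absorption Theorem of [4].) If such an algebra $A$ has a proper subdirect subalgebra of $A^2$ that is *linked*, meaning connected as a bipartite graph, then $A$ has a proper nonempty subalgebra that absorbs it by a ternary term.

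We also use Post's result [19] that Boolean majority of any odd arity is a composition of ternary majorities.

The chains of subalgebras in Section 3 follow Zhuk's strong subalgebras [20, 21] and Brady's stable subalgebras [6]. Passing to a minimal reduct is an idea from [2]. Section 4 draws on the minimal sets of tame congruence theory [13] and on Maróti's retractions of instances [16]. Our test is a nonabelian analogue of the one in [18]. What we need from these sources is proved below.

The proof adds constraints one at a time. It maintains that every partial assignment that passes the test and has "stable" values extends to a solution. Section 3 shows that a failure would be an obstruction modulo one prime $p$. Section 4 builds $p$-groups acting on actual solutions, and uses the test to remove that obstruction.

## 2. The algorithm

### 2.1 Sections and strategies

Fix a prime $p$. For a finite set $X$, let $\mathfrak n(X)$ be the algebra of polynomials over $\mathbb F_p$ without constant term in noncommuting indeterminates $\xi_u$ $(u\in X)$, modulo all monomials of degree at least $d$. Then $1+\mathfrak n(X)$ is a finite $p$-group. Put $[u]=1+\xi_u$, and let $G_p(X)$ be the subgroup generated by these elements.

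If $\mathfrak m$ is an $\mathbb F_p$-algebra with $\mathfrak m^d=0$, substitution extends any map $X\to1+\mathfrak m$ uniquely to a homomorphism $G_p(X)\to 1+\mathfrak m$. A $p$-group of permutations of at most $d$ points embeds in the unitriangular group, a Sylow $p$-subgroup of $\mathrm{GL}_d(\mathbb F_p)$. Hence:

**(G)** *Every map from $X$ to $G_p(Y)$, or to a $p$-group of permutations of at most $d$ points, extends uniquely to a homomorphism on $G_p(X)$.*

In particular, a map $\phi:X\to Y$ induces $\phi_*:G_p(X)\to G_p(Y)$. For $X\subseteq Y$ we regard $G_p(X)$ as a subgroup of $G_p(Y)$.

Let $F=(F_y)_{y\in V}$ with $F_y\subseteq A_y$. For a constraint $(C,R)$ write $R|F=R\cap\prod_{y\in C}F_y$. A *$p$-section over $F$* is a tuple $g\in\prod_yG_p(F_y)$ such that, for every constraint,
$$(g_y)_{y\in C}\in\big\langle\,([t_y])_{y\in C}\;:\;t\in R|F\,\big\rangle. \tag{1}$$
Equivalently, some $w\in G_p(R|F)$ satisfies $(\mathrm{pr}_y)_*w=g_y$ for all $y\in C$. The section *extends* a partial assignment $a$ on $S\subseteq V$ if $g_y=[a_y]$ for all $y\in S$.

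Let $K$ be a family of relations $K_{xy}\subseteq A_x\times A_y$, for all $x,y\in V$ including $x=y$. For an assignment $a$ on $S\neq\emptyset$, put
$$K[a]_y=\{v\in A_y:(a_x,v)\in K_{xy}\text{ for all }x\in S\}.$$
Call $a$ *$K$-viable* if $a_y\in K[a]_y$ for all $y\in S$ and, for every prime $p\le d$, some $p$-section over $K[a]$ extends $a$.

A *window* is a constraint $(C,R)$ together with a set $S=C\cup\{x,y\}$, where $x,y\in V$. For a given window, let $W_K$ be the set of $K$-viable assignments on $S$ that satisfy $(C,R)$. We call $K$ a *strategy* if
$$\mathrm{pr}_{z,z'}W_K=K_{zz'}\qquad\text{for every window and all }z,z'\in S. \tag{2}$$
The inclusion $\subseteq$ holds automatically.

> **Algorithm.** Start with $K_{xy}=A_x\times A_y$. While some pair in some $K_{zz'}$ violates (2), delete it. Accept if the final relations are nonempty.

Viability is monotone in $K$, so the algorithm computes the largest strategy. A solution $\sigma$ gives the strategy $K_{xy}=\{(\sigma_x,\sigma_y)\}$. Therefore the largest strategy contains all pairs of all solutions, and satisfiable instances are accepted.

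Any two variables lie in a common window. Thus, for a strategy, $K_{xx}$ is the diagonal of a set $D_x$, and every $K_{xy}$ and $W_K$ projects onto $D_z$ in each of its coordinates $z$. In particular, the relations of a strategy are all empty or all nonempty.

**Lemma 1.** *Let $I,I'$ have the same variables and corresponding constraints $(C,R)$, $(C,R')$. Let $f_x:A_x^m\to A'_x$ map each $R^m$ into $R'$. If $K$ is a strategy for $I$, then the relations $f(K)_{xy}=f(K_{xy},\dots,K_{xy})$ form a strategy for $I'$. For the largest strategy of $I$, all $K_{xy}$ and $W_K$ are preserved by the polymorphisms of $I$.*

*Proof.* For $h\in G_p(Y)$ and $u\in X$, let $h_u\in G_p(X\times Y)$ be the image of $h$ under the homomorphism induced by $v\mapsto(u,v)$. For $g\in G_p(X)$, let $g\otimes h$ be the image of $g$ under the homomorphism $[u]\mapsto h_u$. Checking on generators gives
$$[u]\otimes[v]=[(u,v)],\qquad(\phi\times\psi)_*(g\otimes h)=\phi_*g\otimes\psi_*h .$$

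Let $a^1,\dots,a^m$ be $K$-viable on the same set, with $p$-sections $g^1,\dots,g^m$. Put $a=f(a^1,\dots,a^m)$ and $g_y=(f_y)_*(g^1_y\otimes\dots\otimes g^m_y)$, bracketed from the left. If $w^i$ witnesses (1) for $g^i$, then $f_*(w^1\otimes\dots\otimes w^m)$ witnesses it for $g$. So $g$ is a $p$-section over $f(K)[a]$ extending $a$, and $a$ is $f(K)$-viable.

This gives (2) for $f(K)$. If $I'=I$ and $K$ is largest, then $f(K)\subseteq K$, so $a$ is $K$-viable as well. ∎

### 2.2 Running time

At most $|V|^2d^2$ pairs are deleted, and a window carries at most $d^2|R|$ assignments satisfying its constraint. So there are $N^{O(1)}$ viability tests. For each prime, a test asks whether certain cosets in
$$U=\prod_{y\in V}(1+\mathfrak n(A_y))$$
have a common element. These cosets are defined by the conditions (1) and $g_y=[a_y]$. We store a coset as a representative and a list of generators, and use the subgroup-tower method of [12].

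The *coordinates* of an element of $U$ are its coefficients at nonconstant monomials. There are $M\le|V|d^d$ of them. Order them by nondecreasing degree, and let $U^{(i)}$ consist of the elements whose first $i$ coordinates vanish. This is a normal subgroup. Coordinate $i+1$ is a homomorphism $U^{(i)}\to\mathbb F_p$ with kernel $U^{(i+1)}$. Any generating set can therefore be reduced to at most $M$ elements: whenever two generators have their first nonzero coordinate in the same position, multiply one by a power of the other to clear it.

Suppose we are given a coset $gL$, and membership tests for a coset $X=g'L'$ and for $L'$, where $[L:L\cap L']\le p$. Then we can compute $gL\cap X$. We find a transversal of $L\cap L'$ in $L$, test the at most $p$ candidate representatives, and obtain generators of $L\cap L'$ by Schreier's lemma and reduction.

Now let $X$ be any coset given by generators. We test whether $h\in XU^{(i)}$ by intersecting $h^{-1}X$ successively with $U^{(1)},\dots,U^{(i)}$. With these tests, we intersect any coset with $X$ by intersecting it successively with $XU^{(1)},\dots,XU^{(M)}=X$. Each step has index at most $p$.

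A viability test thus takes time polynomial in $N$ and $M$. The algorithm runs in time $d^{O(d)}N^{O(1)}$.

## 3. Stable points

In Sections 3 and 4, fix a finite algebra $(A,c)$, where $c$ is idempotent and cyclic of odd arity $\ell\ge3$. Assume that $c$ is *minimal*: it belongs to the clone generated by any cyclic $\ell$-ary term operation of $(A,c)$. An *algebra* will mean a finite nonempty member of the variety generated by $(A,c)$.

### 3.1 Absorption

A subalgebra $B'\le B$ *absorbs* $B$ if some ternary term takes values in $B'$ whenever at least two of its arguments lie in $B'$. Absorption passes to images and preimages under surjective homomorphisms. Also, $B'\cap X$ absorbs any subalgebra $X$ that meets $B'$.

An algebra is *absorption-free* if no proper subalgebra absorbs it. A product of two absorption-free algebras is absorption-free. Indeed, an absorbing subalgebra projects onto the first factor, and by idempotence each of its fibres absorbs the second. Call $Q$ *primitive* if it is simple and absorption-free and $|Q|\ge2$.

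**Lemma 2.** *If $B$ is absorption-free, $Q$ is primitive and $T\le B\times Q$ is subdirect, then $T$ is either $B\times Q$ or the graph of a homomorphism $B\to Q$.*

*Proof.* The transitive closure of "having a common $T$-neighbour" is a congruence of $Q$. If it is equality, $T$ is such a graph. Otherwise $T$ is linked. Then $\{((b,q),(b',q')):(b,q')\in T\}$ is a linked subdirect relation on the absorption-free algebra $B\times Q$. It is full by (E2), so $T$ is full. ∎

**Lemma 3** (cf. [2]). *A single ternary term witnesses every absorption. Hence three pairwise intersecting absorbing subalgebras have a common point.*

*Proof.* Let $B'$ absorb $B$. Write Boolean $\ell$-ary majority as a composition of ternary majorities, and replace these by the absorbing term. The resulting term has its value in $B'$ whenever a majority of its arguments lie in $B'$. Applying $c$ to its $\ell$ cyclic shifts gives a cyclic term $c'$ with the same property.

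By minimality, $c$ is a composition of copies of $c'$. Replace these by Boolean majorities. We obtain a self-dual Boolean function $\beta$ such that $c(u_1,\dots,u_\ell)\in B'$ whenever $u_i\in B'$ on a set of positions accepted by $\beta$.

Now $\beta$ accepts either $\{1,\dots,(\ell+1)/2\}$ or its complement. Since $c$ is cyclic, its value lies in $B'$ whenever $(\ell+1)/2$ cyclically consecutive arguments do. So $c(x,\dots,x,y,\dots,y,z,\dots,z)$, with three fixed blocks each shorter than $\ell/2$, witnesses the absorption.

For the last assertion, apply this term to points of the three pairwise intersections. ∎

### 3.2 Steps

A *step* $B'<B$ is of one of two kinds:

* an *absorption step*, where $B'$ is a proper absorbing subalgebra of $B$;
* a *block step*, where $B'=h^{-1}(q)$ for a homomorphism $h$ from $B$ onto a primitive algebra $Q$ and some $q\in Q$.

We regard the kind, and the map $h$, as part of the step. Write $X\lll B$ if a possibly empty chain of steps leads from $B$ down to $X$. A point $b$ is *reachable* in $B$ if $\{b\}\lll B$.

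Preimages of steps under surjective homomorphisms are steps of the same kind. A nontrivial absorption-free algebra has a primitive quotient, so each of its points lies in a block step. It follows that every algebra has a reachable point.

**Lemma 4.**

1. *Let $h:B\to Q$ be onto a primitive algebra. If $X<B$ is a step and $h(X)\ne Q$, then it is a block step whose map has the same kernel as $h$. If $X\lll B$, then $h(X)$ is $Q$ or a singleton.*
2. *Let $B'<B$ be a step. If $X\lll B$ meets $B'$ and $X\not\subseteq B'$, then $X\cap B'<X$ is a step of the same kind. For a block step, its map is the restriction of the original map.*
3. *If $X,Y\lll B$ intersect, then $X\cap Y\lll X$.*

*Proof.* (1) An absorbing subalgebra maps onto $Q$. For a block step with map $h':B\to Q'$, Lemma 2 shows that the image of $(h,h')$ is $Q\times Q'$ or the graph of a bijection. In the first case $h(X)=Q$, and in the second the kernels agree. The last assertion follows along a chain.

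(2) This is clear for absorption steps, and follows from (1) for block steps.

(3) Use induction on $|B|$. The case $X=B$ is trivial, so let $X\lll B'<B$ and $Y=Y_n<\dots<Y_0=B$. By (2), $B'\cap Y_j\lll Y_j$. Applying (2) to the step $Y_{j+1}<Y_j$ then gives $B'\cap Y_{j+1}\lll B'\cap Y_j$. Thus $B'\cap Y\lll B'$, and the induction hypothesis applies in $B'$. ∎

For a prime $p\nmid\ell$, let $\mathbf Z_p$ be $\mathbb F_p$ with the operation $\ell^{-1}(x_1+\dots+x_\ell)$. Every term acts on it as a linear form whose *coefficients* sum to 1.

Start with $c(x,y,z,\dots,z)$ and apply $u\mapsto c(u,z,\dots,z)$ a further $p-2$ times. This gives a term $s$ with
$$s(x,y,z)=x+y-z\quad\text{on }\mathbf Z_p. \tag{3}$$
In particular, the proper subalgebras of $\mathbf Z_p$ are singletons. Call a term *$p$-regular* if its first variable has nonzero coefficient.

**Lemma 5.** *Let $B'<B$ be a step and let $X,Y\lll B$. If $B',X,Y$ intersect pairwise but have no common point, then $B'<B$ is a block step with quotient isomorphic to $\mathbf Z_p$, for a prime $p\nmid\ell$.*

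*Proof.* Take chains $(X_i)$ and $(Y_j)$ from $X_0=Y_0=B$ down to $X$ and $Y$. Choose $i+j$ least with $B'\cap X_i\cap Y_j=\emptyset$. Then $i,j\ge1$. Put
$$D=X_{i-1}\cap Y_{j-1},\qquad D_1=B'\cap D,\qquad D_2=X_i\cap D,\qquad D_3=Y_j\cap D.$$
The sets $D_1,D_2,D_3$ intersect pairwise and have no common point, so they are proper subsets of $D$. By Lemma 4 they are steps in $D$, and $D_1$ has the kind and quotient of $B'$.

By Lemma 3, at least one is a block step. Suppose $D_\alpha$ is one, with map $h_\alpha:D\to Q_\alpha$, and let $\{\alpha,\beta,\gamma\}=\{1,2,3\}$. The set $D_\beta$ meets $D_\alpha$ without being contained in it, so $h_\alpha(D_\beta)=Q_\alpha$. If $D_\gamma$ were absorbing, $D_\beta\cap D_\gamma$ would absorb $D_\beta$. It would then map onto $Q_\alpha$ and meet $D_\alpha$, which is impossible.

Thus all three are block steps. The image $T$ of $D$ in $Q_1\times Q_2\times Q_3$ is proper and has full binary projections. By Lemma 2, each coordinate of $T$ is a function of the other two.

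So $T$ is the graph of a homomorphism $Q_2\times Q_3\to Q_1$ that is bijective in each argument. Fix $(0_1,0_2,0_3)\in T$. Setting one argument to $0_3$ or $0_2$ identifies $Q_2$ and $Q_3$ with $Q=Q_1$. The homomorphism becomes a cancellative operation $+:Q^2\to Q$ that has a neutral element $0$ and commutes with $c$.

Put $\eta(x)=c(x,0,\dots,0)$. A vector is the sum of its one-coordinate parts, and $c$ is cyclic. Therefore
$$c(x_1,\dots,x_\ell)=\eta(x_1)+\dots+\eta(x_\ell)$$
in any order and any bracketing. Idempotence makes $\eta$ injective, hence bijective. As $\ell\ge3$, the operation $+$ is commutative and associative. So $(Q,+)$ is an abelian group, and $\ell\eta(x)=x$. Every subgroup defines a congruence of $Q$, so simplicity gives $Q\cong\mathbf Z_p$. ∎

### 3.3 The obstruction

A point of an algebra $B$ is *stable* if it is the image of a reachable point under some surjective homomorphism $\widetilde B\to B$ of algebras.

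**Lemma 6.**

1. *If $P\le B$ contains all stable points of $B$, then these points are stable in $P$.*
2. *Let $W\le\prod_{x\in S}B_x$ be subdirect, and let $a\in\mathrm{pr}_{S'}W$ have stable values. Then every reachable point of the fibre $W_a=\{w\in W:w|_{S'}=a\}$ has stable values in all coordinates.*

*Proof.* (1) Let $\widetilde B\to B$ be surjective. The preimage $\widetilde P$ of $P$ contains all reachable points of $\widetilde B$. Intersect with $\widetilde P$ a chain leading to one of them. Absorption steps remain absorption steps or become equalities. Block steps remain block steps, because every block contains a reachable point of $\widetilde B$. So the point is reachable in $\widetilde P$, and $\widetilde P$ maps onto $P$.

(2) For $x\in S'$, choose a surjection $f_x:\widetilde B_x\to B_x$ and a reachable point $\tilde a_x$ over $a_x$. The algebra
$$\widetilde W=\{(w,(u_x)_{x\in S'}):w\in W,\ f_x(u_x)=w_x\}$$
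maps onto each $\widetilde B_x$. By Lemma 4(3), the conditions $u_x=\tilde a_x$ define a subalgebra $\lll\widetilde W$. This subalgebra is a copy of $W_a$. So a reachable point of $W_a$ lifts to a reachable point of $\widetilde W$, and $\widetilde W$ maps onto every $B_y$. ∎

**Proposition 7.** *Let $T\le\prod_{x\in S}P_x$ be subdirect. Let $a\in\prod_{x\in S}P_x$ have stable values, with $(a_x,a_y)\in\mathrm{pr}_{x,y}T$ for all $x,y$, and suppose $a\notin T$. Then there are $x\in S$ and a prime $p\nmid\ell$ such that*
$$\tau(a,t^1,\dots,t^n)\notin T$$
*for every $p$-regular term $\tau$ and all $t^j\in T$ with $t^j_x=a_x$.*

*Proof.* Choose surjections $\widetilde P_x\to P_x$ and reachable points $\tilde a_x$ over $a_x$. The hypotheses hold for $\tilde a$ and the full preimage of $T$. The conclusion there implies the conclusion for $T$, since each $t^j$ can be lifted with value $\tilde a_x$ at $x$. So assume that every $a_x$ is reachable.

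Next, project onto a minimal set of coordinates on which $a$ is outside the projection of $T$. We may then assume that $S=\{1,\dots,m\}$, that $m\ge3$, and that every proper restriction of $a$ extends to a tuple of $T$. We take $x=1$.

The subalgebra $Y=\{u:(u,a_2,\dots,a_m)\in T\}$ is nonempty and omits $a_1$. A chain from $P_1$ to $\{a_1\}$ therefore has a step $B'<B$ with $Y\cap B\ne\emptyset$ and $Y\cap B'=\emptyset$.

Inside $T_B=\{t\in T:t_1\in B\}$, consider the three subalgebras defined by
$$t_1\in B',\qquad t_2=a_2,\qquad (t_3,\dots,t_m)=(a_3,\dots,a_m).$$
They intersect pairwise and have no common point. The first is the preimage of the step $B'<B$. The other two are $\lll T_B$ by Lemma 4(3). By Lemma 5, $B'$ is a block of a surjection $h:B\to\mathbf Z_p$ onto a primitive algebra.

Suppose that $\tau(a,t^1,\dots,t^n)\in T$, with $\tau$ and the $t^j$ as in the statement. By idempotence this tuple has the form $(a_1,z)$. Choose $b\in Y\cap B$ and replace $a$ by $(b,a_2,\dots,a_m)\in T$. This gives $(b',z)\in T$, where $b'=\tau(b,a_1,\dots,a_1)\in B$. Since $h(b)\ne h(a_1)$ and $\tau$ is $p$-regular, $h(b')\ne h(a_1)$.

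Consider the subdirect relation
$$W=\{(u,v,z):(u,z),(v,z)\in T\}\le P_1\times P_1\times P_2\times\dots\times P_m.$$
Let $W_0\lll W$ be defined by $u,v\in B$. The homomorphism $\delta=h(u)-h(v)$ from $W_0$ to $\mathbf Z_p$ takes both zero and nonzero values, so it is onto.

Now restrict the coordinates of $z$ along chains down to $a_2,\dots,a_m$, one step at a time. This gives $W_0\supseteq W_1\supseteq\cdots$, all containing $(b,b,a_2,\dots,a_m)$. By Lemma 4, each proper inclusion is a step, and the map of each block step depends only on $z$.

We claim that $\delta$ is onto on every $W_i$. If it is onto on $W_i$ but not on $W_{i+1}$, then by Lemma 4(1) its restriction to $W_i$ depends only on $z$. But $(u,v,z)\in W_i$ implies $(u,u,z)\in W_i$. So $\delta$ vanishes on $W_i$, a contradiction.

At the end of the chain we find that the subalgebra $h(Y\cap B)$ has more than one element. It is therefore $\mathbf Z_p$, contradicting $Y\cap B'=\emptyset$. ∎

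## 4. Rounding a section

**Proposition 8.** *Consider an instance whose domains $F_y$ are algebras of size at most $d$ and whose relations are subalgebras. Suppose that every reachable point of every $F_y$ is the value at $y$ of some solution. Let $p\nmid\ell$ be prime, and let $a$ be an assignment on $S$. If $p\le d$, suppose that some $p$-section over $F$ extends $a$.*

*Then there are a $p$-regular term $\tau$ and solutions $\sigma^1,\dots,\sigma^n$ such that $\tau(a,\sigma^1|_S,\dots,\sigma^n|_S)$ extends to a solution.*

*Proof.* Let $P_y\le F_y$ be the set of values of solutions at $y$. A *regular family* is a family of maps
$$\mu_y(u)=\tau(u,\sigma^1_y,\dots,\sigma^n_y)\qquad(y\in V,\ u\in F_y),$$
where $\tau$ is $p$-regular and the $\sigma^j$ are solutions. Regular families are closed under composition. They preserve every constraint relation and every $P_y$.

**Step 1: a minimal retraction.** We first prove the following claim.

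*If a subalgebra $P\le B$ contains all reachable points of $B$, and $u\in B$, then $\tau(u,b_1,\dots,b_n)\in P$ for some $p$-regular $\tau$ and some $b_i\in P$.*

Use induction on $|B|$, the case $|B|=1$ being trivial. If $B$ is absorption-free, then $u$ lies in a block step $B'$, and we apply induction to $P\cap B'\le B'$. Otherwise, let $B'<B$ be absorbing and let $b$ be reachable in $B'$, so that $b\in P$. Some variable of the absorbing term has nonzero coefficient. Substitute $u$ for it and $b$ for the other two. The result lies in $B'$, and again induction applies. This proves the claim.

Apply the claim repeatedly, extending the parameters $b_i$ to solutions each time. We obtain a regular family $\mu$ with $\mu_y(F_y)\subseteq P_y$ for all $y$. Among such families choose $e$ with $\sum_y|e_y(F_y)|$ least. Passing to a power, assume $e\circ e=e$. Since $e=e^{p-1}$, we can represent $e$ by a term with first coefficient 1.

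Put $E_y=e_y(F_y)\subseteq P_y$. For any regular family $\mu$, minimality applied to $e\mu e$ shows that
$$e_y\mu_y\text{ permutes }E_y\text{ for every }y. \tag{4}$$

**Step 2: a $p$-group on each retract.** Fix $y$ and write $E=E_y$. A *polynomial* will mean an operation on $E$ obtained from a term by fixing some variables to elements of $P_y$. Its coefficients are those of the remaining variables on $\mathbf Z_p$. An operation may have several representations, and a statement about its coefficients refers to some representation. Under composition, coefficients combine as they do for linear forms.

By (4), a unary polynomial with nonzero coefficient is a permutation. Let $\Gamma_y$ be the group of unary polynomials with coefficient 1. We show that $\Gamma_y$ is a $p$-group.

Choose $b\in E$ and put $u\cdot v=e_y(s(u,v,b))$, with $s$ as in (3). This operation has coefficients $(1,1)$, so it is a quasigroup operation. Let $q=p\,|E|!$. Multiplying $u$ by $v$ on the right $q-1$ times gives the quotient $u/v$. Doing so on the left gives $v\backslash u$. Both have coefficient $1$ in $u$ and $-1$ in $v$. Hence
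$$m(u,v,w)=\big(u/(v\backslash v)\big)\cdot(v\backslash w)$$
is a polynomial with coefficients $(1,-1,1)$, and $m(u,v,v)=m(v,v,u)=u$.

Let $J$ be the set of unary polynomials with coefficient 0. It is closed under composition on either side with any unary polynomial. If $f\in J$ and $f\circ f=f$, then $x\mapsto m(x,f(x),b)$ is a permutation that is constant on $f(E)$. So $f$ is constant.

Put $\kappa=|J|+1$. Any composite of $\kappa$ members of $J$ has two equal initial segments, so $f'=f'\circ f''$ for an initial segment $f'$ and some $f''\in J$. Some power of $f''$ is idempotent, hence constant. Therefore $f'$, and with it the whole composite, is constant.

Write $u\equiv_i v$ if every composite of $i$ members of $J$ agrees on $u$ and $v$. Then $\equiv_0$ is equality and $\equiv_\kappa$ is total. Each $\equiv_i$ is preserved by unary polynomials, hence by all polynomials. Members of $J$ map $\equiv_{i+1}$ into $\equiv_i$. We claim that for $\gamma\in\Gamma_y$,
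$$\gamma(u)\equiv_{i+1}u\quad\Longrightarrow\quad\gamma^p(u)\equiv_i u. \tag{5}$$

Put $v=\gamma(u)$, and let $w\equiv_{i+1}u$. The polynomial
$$x\mapsto m\big(\gamma(x),\,m(x,u,v),\,m(w,u,v)\big)$$
belongs to $J$. Comparing its values at $w$ and $u$ gives $\gamma(w)\equiv_i m(w,u,v)$.

Define $f_0(x)=u$ and $f_{j+1}(x)=m(f_j(x),u,x)$. Then $f_j$ has coefficient $j$, and $f_j(u)=u$. Since $\gamma^j(u)\equiv_{i+1}u$ for all $j$, the preceding paragraph gives $\gamma^j(u)\equiv_i f_j(v)$ by induction. Finally $f_p\in J$, so $f_p(v)\equiv_i f_p(u)=u$. This proves (5).

Applying (5) successively to $\gamma,\gamma^p,\gamma^{p^2},\dots$ gives $\gamma^{p^\kappa}=1$. Thus $\Gamma_y$ is a $p$-group.

**Step 3: acting on a solution.** Fix a solution $\sigma$. For $u\in F_y$, define $\gamma_{y,u}\in\Gamma_y$ by
$$\gamma_{y,u}(v)=e_y\big(s(v,e_y(u),\sigma_y)\big).$$
For a constraint $(C,R)$ and $t\in R$, the tuple $(\gamma_{y,t_y})_{y\in C}$ maps $R|E=R\cap\prod_{y\in C}E_y$ into itself, and so permutes it.

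Suppose $p\le d$, and let $g$ be a $p$-section extending $a$. By (G), the map $[u]\mapsto\gamma_{y,u}$ extends to a homomorphism $G_p(F_y)\to\Gamma_y$. Let $\pi_y$ be the image of $g_y$. By (1), $\pi$ permutes every $R|E$, and $\pi_y=\gamma_{y,a_y}$ for $y\in S$. If $p>d$, all the $\Gamma_y$ are trivial, and $\pi_y=\mathrm{id}$ has the same two properties.

Now $e(\sigma)$ is a solution lying in $\prod_yE_y$. Hence $\pi(e(\sigma))$ is a solution. Its value at $y\in S$ is
$$e_y\big(s(e_y(\sigma_y),e_y(a_y),\sigma_y)\big).$$
This is a single term evaluated at $a$ and at solutions, and the coefficient of $a$ is 1. ∎

## 5. Proof of Theorem A

It remains to prove the following statement.

**Theorem 9.** *A Taylor instance with a nonempty strategy has a solution.*

*Proof.* **Normalization.** Choose a unary polymorphism $\varepsilon$ whose total image size is least. Passing to a power, assume $\varepsilon\circ\varepsilon=\varepsilon$. Restrict the instance to the images of $\varepsilon$. By Lemma 1 it still has a nonempty strategy.

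If $f$ was a WNU polymorphism, then $\varepsilon f$ is one for the restricted instance. Its diagonal $u\mapsto\varepsilon f(u,\dots,u)$ is bijective by minimality. The inverse of the diagonal is one of its powers, so composing with it gives an idempotent WNU polymorphism.

Apply (E1) to the product $A$ of the domains, with this operation and an odd prime $\ell>|A|$. Among the cyclic $\ell$-ary term operations, choose $c$ generating an inclusion-minimal clone. Then $c$ is a polymorphism. Each domain is a quotient of $(A,c)$, so Sections 3 and 4 apply.

Let $K$ be the largest strategy. By Lemma 1 its sets $D_x$ are subalgebras. Restrict the instance to them. Then $K$ remains a strategy, and we may assume $D_x=A_x$.

Let $I_j$ consist of the domain constraints and the first $j$ other constraints, and let $K^j$ be its largest strategy. Removing constraints preserves viability and strategies. Hence $K^{j-1}\supseteq K^j\supseteq K$. Thus all relations $K^j_{xy}$, and the sets $W_{K^j}$ of all windows of $I_j$, are subdirect subalgebras of products of the $A_x$.

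Call a partial assignment $a$ *stable* if each $a_x$ is stable in $A_x$. We prove by induction on $j$:

> $(*)_j$ Every stable partial assignment that is $K^j$-viable in $I_j$ extends to a solution of $I_j$.

This is trivial for $j=0$. Assume $(*)_{j-1}$, and let $(C,R)$ be the $j$-th constraint.

**Stable pairs extend.** Let $(u,v)\in K^j_{xy}$ be stable. Consider the window formed by $(C,R)$ and $C\cup\{x,y\}$. By (2) and Lemma 6(2), the pair extends to a stable member of $W_{K^j}$. This assignment is $K^{j-1}$-viable in $I_{j-1}$, so it extends to a solution of $I_{j-1}$. That solution also satisfies $(C,R)$. Thus
$$\text{every stable pair in }K^j_{xy}\text{ extends to a solution of }I_j. \tag{6}$$
Taking $x=y$, we see that $I_j$ is satisfiable. Moreover, the set $P_x$ of values of its solutions at $x$ contains all stable points of $A_x$.

**Stable viable assignments extend.** Let $a$ be stable and $K^j$-viable on $S$. Let $T\le\prod_{x\in S}P_x$ be the projection of the solution set of $I_j$, and suppose $a\notin T$.

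By Lemma 6(1), each $a_x$ is stable in $P_x$. By (6), every pair of values of $a$ extends to a tuple of $T$. Let $x$ and $p$ be given by Proposition 7.

Restrict $I_j$ to the subalgebras
$$F_y=\{v:(a_x,v)\in K^j_{xy}\}.$$
The solutions of this restriction are exactly the solutions of $I_j$ with value $a_x$ at $x$. By Lemma 6(2), each reachable point of $F_y$ is stable in $A_y$. By (6), it is the value at $y$ of such a solution.

Since $K^j[a]_y\subseteq F_y$, viability provides a $p$-section over $F$ extending $a$ if $p\le d$. Proposition 8 now gives a $p$-regular term $\tau$ and tuples $t^i\in T$ with $t^i_x=a_x$ such that $\tau(a,t^1,\dots,t^n)\in T$. This contradicts Proposition 7, and proves $(*)_j$.

In particular every $I_j$, including the whole instance, is satisfiable. ∎

*Proof of Corollary D.* Compute the core of the structure by trying all $d^d$ self-maps. The structure is tractable exactly when its core has an idempotent polymorphism satisfying $f(y,x,y,z)=f(x,y,z,x)$ [14, 17]. The tables of such operations are the solutions of an instance of size $N^{O(1)}$ over the core with constants.

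If the structure is tractable, this instance is Taylor, and it remains Taylor when variables are fixed. So we can find a table one entry at a time using Theorem A. Accept exactly when this process produces a table that passes direct verification. ∎

## 6. From $p$-groups to linear equations

A *partial solution* on $S$ is an assignment satisfying all constraints whose scopes lie in $S$. A *linearly $k$-consistent family* consists of nonempty sets $\mathcal P_S$ of partial solutions, for $|S|\le k$, with two properties.

1. For $S'\subseteq S$, the set of restrictions of $\mathcal P_S$ to $S'$ is $\mathcal P_{S'}$.
2. For every $a\in\mathcal P_S$ and every prime $p\le d$, there are $z_{T,b}\in\mathbb F_p$ $(|T|\le k,\ b\in\mathcal P_T)$ with
$$z_{S,a}=1,\qquad z_{T',b'}=\sum_{b\in\mathcal P_T,\ b|_{T'}=b'}z_{T,b}\quad(T'\subseteq T). \tag{7}$$

Cohomological $k$-consistency [18] accepts exactly when there is such a family for which (7) is solvable over $\mathbb Z$, with the extra conditions $z_{S,a'}=0$ for $a'\ne a$. Every solution gives such a family. By Theorem 9, Theorem B therefore follows from the next proposition.

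**Proposition 10.** *If $k\ge d^2+2r+2$, every instance with a linearly $k$-consistent family has a nonempty strategy.*

The proof is a degree bound for refuting systems of cosets in the group $U$ of Section 2.2.

### 6.1 A degree bound

Fix $p$. Give each coordinate of $U$ a *weight* equal to the degree of its monomial. A function $U\to\mathbb F_p$ has *weight at most $w$* if it is a polynomial in the coordinates of weighted degree at most $w$.

Let $U_j$ consist of the elements whose coordinates of weight less than $j$ vanish. Then $U_1=U$ and $U_d=1$. Each $U_j/U_{j+1}$ is central in $U/U_{j+1}$, and is identified with an $\mathbb F_p$-vector space by the coordinates of weight $j$.

Call $\rho:U\to U$ *admissible* if, for every $j$, each weight-$j$ coordinate of $\rho(g)$ has weight at most $j$ as a function of $g$. The identity, constant maps, and pointwise products of admissible maps are admissible. Precomposition with an admissible map does not increase weight.

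If $b\in U_w$ and $\lambda$ has weight at most $w$, then
$$g\mapsto b^{\lambda(g)}=\sum_{i<p}\binom{\lambda(g)}{i}(b-1)^i \tag{8}$$
is admissible, since $(b-1)^i$ involves only monomials of degree at least $iw$. Exponents are read in $\{0,\dots,p-1\}$, and $b^{-\lambda}$ means $(b^{-1})^\lambda$.

**Lemma 11.** *Let $H\le U$, and let $\phi:H\to\mathbb F_p$ be a homomorphism vanishing on $H\cap U_{w+1}$. For any $g_0\in U$, the function $g_0h\mapsto\phi(h)$ extends from $g_0H$ to a function on $U$ of weight at most $w$.*

*Proof.* Translations are admissible, so assume $g_0=1$. We construct admissible maps $\rho_j$ with $\rho_j(H)\subseteq H\cap U_j$, starting from $\rho_1=\mathrm{id}$.

Choose elements $b_{ji}\in H\cap U_j$ giving a basis of the image of $H\cap U_j$ in $U_j/U_{j+1}$. For $g\in H$, the coefficients $\lambda_{ji}(g)$ of $\rho_j(g)$ in this basis are linear forms in the weight-$j$ coordinates of $\rho_j(g)$. Use the same forms for all $g\in U$. They have weight at most $j$. Set $\rho_{j+1}=\rho_j\cdot\prod_i b_{ji}^{-\lambda_{ji}}$.

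Since $\phi\circ\rho_{w+1}$ vanishes on $H$, we have $\phi=\sum_{j\le w}\sum_i\phi(b_{ji})\lambda_{ji}$ on $H$. ∎

**Lemma 12.** *Let $X_1,\dots,X_n$ be cosets in $U$, where membership in $X_i$ depends only on the components indexed by $C_i\subseteq V$. Suppose $\mathcal I_0\supseteq\dots\supseteq\mathcal I_{d^2}$ are vector spaces of functions $U\to\mathbb F_p$ such that:*

1. *$1\notin\mathcal I_0$;*
2. *if $f\in\mathcal I_s$ and $f'$ has weight at most $w\le s$, then $ff'\in\mathcal I_{s-w}$;*
3. *every function of the components in $C_i$ that vanishes on $X_i$ belongs to $\mathcal I_{d^2}$.*

*Then $\bigcap_iX_i\ne\emptyset$.*

*Proof.* Put $X^j=\bigcap_iX_iU_j$. We show for $j=1,\dots,d$ that $X^j\ne\emptyset$, and that every function of weight at most $d$ vanishing on $X^j$ lies in $\mathcal I_{d(d-j)}$. This is trivial for $X^1=U$. Assume it for some $j<d$, and put $s=d(d-j)$.

Write $X_i=g_iH_i$. The group $H_iU_{j+1}$ is normal in $H_iU_j$, with elementary abelian quotient. Apply Lemma 11, within the components $C_i$, to the linear functionals of this quotient. We obtain functions of weight at most $j$ whose common zero set in $X_iU_j$ is $X_iU_{j+1}$. They lie in $\mathcal I_{d^2}$ by hypothesis 3. Let $\Phi$ be the span of all these functions, over all $i$.

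On the coset $X^j=g_0H$, each member of $\Phi$ is a constant plus a homomorphism of $H$. So evaluation maps $X^j$ onto an affine subspace of the dual space $\Phi^*$, and $X^{j+1}$ is the preimage of 0. If $X^{j+1}$ were empty, some $\phi\in\Phi$ would equal 1 on $X^j$. Then $1=\phi+(1-\phi)\in\mathcal I_s$, a contradiction.

We may therefore take $g_0\in X^{j+1}=g_0H'$. The group $H/H'$ is an $\mathbb F_p$-vector space, and the maps $h\mapsto\phi(g_0h)$, for $\phi\in\Phi$, form its whole dual.

Choose a basis $(b_iH')$ of $H/H'$, with $b_i\in H\cap U_{w_i}$, such that the image of each $H\cap U_w$ is spanned by the basis elements with $w_i\ge w$. The $i$-th coordinate functional vanishes on $H\cap U_{w_i+1}$. By Lemma 11, it is given on $X^j$ by a function $\lambda_i$ of weight at most $w_i$. This function agrees on $X^j$ with a member of $\Phi$, so $\lambda_i\in\mathcal I_s$.

The admissible map
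$$\rho(g)=g\prod_i b_i^{-\lambda_i(g)}$$
sends $X^j$ into $X^{j+1}$. Let $f$ have weight at most $d$ and vanish on $X^{j+1}$. Then $f\circ\rho\in\mathcal I_s$.

By (8), $f\circ\rho$ is a polynomial of weighted degree at most $d$ in the coordinates of $g$ and the $\lambda_i$, where $\lambda_i$ is given weight $w_i$. Formally setting all $\lambda_i$ to zero gives $f$. Hence
$$f\circ\rho-f=\sum_i\lambda_if_i$$
with each $f_i$ of weight at most $d$. By hypothesis 2, $f\in\mathcal I_{s-d}$. This completes the induction, and $X^d=\bigcap_iX_i$. ∎

### 6.2 Proof of Proposition 10

Put $K_{xy}=\{(b_x,b_y):b\in\mathcal P_{\{x,y\}}\}$. A window has at most $r+2$ variables. By property 1 of the family, it suffices to show that every $a\in\mathcal P_S$ with $1\le|S|\le r+2$ is $K$-viable. Clearly $a_y\in K[a]_y$ for $y\in S$. Fix a prime $p\le d$ and a solution $z$ of (7).

Let $f:\prod_yA_y\to\mathbb F_p$ depend only on a set $T$ of at most $d^2+r$ variables. Define
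$$\mathsf Ef=\sum_{b\in\mathcal P_{S\cup T},\ b|_S=a}z_{S\cup T,b}\,f(b). \tag{9}$$
By (7), this does not depend on the choice of $T$, and $\mathsf E1=1$.

The map $\mathsf E$ extends linearly to the span $\mathcal L$ of these functions. To see this, choose for each $y$ a basis of the functions on $A_y$ that contains 1. The products with at most $d^2+r$ nonconstant factors form a basis of $\mathcal L$. Define $\mathsf E$ on this basis by (9). Every function of $T$ is a combination of basis products depending only on $T$, so (9) holds throughout.

Let $\iota:\prod_yA_y\to U$ send $b$ to $([b_y])_y$. Let $\mathcal I_s$ consist of the functions $f$ on $U$ such that, for every $f'$ of weight at most $s$,
$$(ff')\circ\iota\in\mathcal L\qquad\text{and}\qquad\mathsf E\big((ff')\circ\iota\big)=0.$$
Hypotheses 1 and 2 of Lemma 12 are immediate.

Take as cosets $X_i$ those defined by (1) with $F=K[a]$, and those defined by $g_y=[a_y]$ for $y\in S$. Each depends on a set $C_i$ of at most $r$ variables.

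Let $f$ depend only on $C_i$ and vanish on $X_i$. Let $f'$ be a product of coordinates of total weight at most $d^2$. Then $(ff')\circ\iota$ depends on a set $T\supseteq C_i$ of at most $d^2+r$ variables. Every $b$ occurring in (9) is a partial solution extending $a$, and $b_y\in K[a]_y$ wherever it is defined. So $([b_y])_{y\in C_i}$ satisfies the condition defining $X_i$, and every summand of (9) vanishes. This proves hypothesis 3.

By Lemma 12 the cosets have a common element. It is a $p$-section over $K[a]$ extending $a$. This proves Proposition 10, and with it Theorem B. ∎

*Proof of Corollary C.* For fixed $\mathbb B$, the numbers $d$, $r$ and $k=d^2+2r+2$ are constants. Sets of partial assignments on at most $k$ variables can be encoded by finitely many relations of arity at most $k$ on the instance.

Start with all partial solutions. Repeatedly delete those that have a deleted restriction, lack an extension required by property 1, or make (7) unsolvable for some prime $p\le d$. This computes the largest linearly $k$-consistent family, or deletes everything if there is none.

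The set of deleted assignments is an inflationary fixed point. In each round the systems (7) are first-order definable, and their solvability is expressed by comparing two ranks over $\mathbb F_p$. By Theorem B, the instance is satisfiable exactly when some assignment survives. ∎
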